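\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title{A polynomial bound in the non-vanishing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{note}[thm]{Notation}
\newtheorem{case}{Case}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ such that $\lambda\Delta$ is integral and $K_X+\Delta$ is pseudo-effective. We prove that $|m(K_X+\Delta)|$ is non-empty, and defines the Iitaka fibration, for some $m\le C\lambda^{e}$, where $C$ and $e$ depend only on $n$. The exponent cannot be smaller than $2^{n-1}$. We also prove an effective non-vanishing theorem for real boundaries. For algebraic coefficients its bound is polynomial in their height.
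\end{abstract}

\maketitle

\section{Introduction}

All varieties in this article are defined over $\C$, and our terminology is that of \cite{KM}, \cite{BCHM} and \cite{BZ}. We are concerned with the following statement, long known as the non-vanishing conjecture.

\begin{thm}[Non-vanishing, \cite{O1}, \cite{HJL}]\label{nv}
Let $(X,\Delta)$ be a projective lc pair with $\R$-boundary. If $K_X+\Delta$ is pseudo-effective, then it is $\R$-linearly equivalent to an effective divisor.
\end{thm}

Gongyo \cite[Theorem 1.5]{G} reduced this to klt pairs with $\Q$-boundary, assuming abundance in lower dimensions and two ACC conjectures, since proved in \cite{HMX2}. Hashizume \cite{Ha} reduced it to smooth varieties with no such assumptions. In 2026 non-vanishing and abundance were proved by OpenAI \cite{O1}; see also Hu--Ji--Liu \cite{HJL}.

It remains to know in which degree the first section appears. There is a degree depending only on the dimension and the coefficient set when that set is finite and rational \cite{O3}, or more generally is a DCC set of rational numbers \cite{HLS}. These are existence statements. Our main theorem gives the dependence on the coefficients.

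\begin{thm}\label{main}
For every $n$ there are constants $C$ and $e$ with the following property. Let $(X,\Delta)$ be a projective lc pair of dimension $n$ such that $K_X+\Delta$ is pseudo-effective, and let $\lambda$ be a positive integer such that $\lambda\Delta$ is integral. Then there is a positive multiple $m$ of $\lambda$ with
$$m\le C\lambda^{e}$$
such that $|m(K_X+\Delta)|$ is non-empty and defines the Iitaka fibration.
\end{thm}

There is no restriction on the Iitaka dimension or on the Cartier index. Example \ref{example} shows that $e\ge 2^{n-1}$, so a power of $\lambda$ is the correct form of the bound. We do not determine the best exponent, and we give no value for $C$.

We also make the passage from $\Q$ to $\R$ effective. For a DCC set $I\subset[0,1]$, let $I_+$ be the additive monoid generated by $I\cup\{1\}$. For $x\ge2$ put
$$\gamma_I(x)=\min\{w-q\mid w\in I_+,\ q\in\Z\cap[0,x],\ w>q\},\qquad \varphi_I(x)=\frac{x^2}{\gamma_I(x)}.$$
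We write $\varphi^{\circ s}$ for the $s$-th iterate of a function $\varphi$. The \emph{rational envelope} of a divisor, or of a vector, is the smallest affine subspace defined over $\Q$ that contains it.

\begin{thm}\label{real}
For every $n$ there is an integer $s$ with the following property. Let $I\subset[0,1]$ be a DCC set and put $\delta=1/\varphi_I^{\circ s}(2)$. Let $(X,\Delta)$ be a projective lc pair of dimension $n$ with coefficients in $I$ such that $K_X+\Delta$ is pseudo-effective. Let $\Delta'\ge(1-\delta)\Delta$ be a boundary in the rational envelope of $\Delta$, and $\lambda$ a positive integer such that $\lambda\Delta'$ is integral. Then $|m(K_X+\Delta')|\ne\emptyset$ for some positive multiple $m\le C\lambda^e$ of $\lambda$.
\end{thm}

This gives the following refinement of Theorem \ref{nv}.

\begin{cor}\label{cor}
Let $(X,\Delta)$ be a projective lc pair of dimension $n$ such that $K_X+\Delta$ is pseudo-effective. There are finitely many positive numbers $a_j$ with sum $1$, boundaries $\Delta_j$ with $\sum a_j\Delta_j\le\Delta$, and positive integers $m_j$, such that $m_j\Delta_j$ is integral and $|m_j(K_X+\Delta_j)|\neq\emptyset$. They can be chosen in either of the following ways.
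\begin{enumerate}
\item If the coefficients of $\Delta$ lie in a DCC set $I\subset[0,1]$, then the $a_j$ and $m_j$ depend only on $n$ and $I$.
\item If the coefficients of $\Delta$ take at most $l$ values, which lie in a number field of degree $d$ and have multiplicative Weil height at most $\lambda$, where $\lambda\ge2$, then $\sum a_j\Delta_j=\Delta$ and $m_j\le\lambda^{c}$, with $c$ depending only on $n$, $d$ and $l$.
\end{enumerate}
\end{cor}

The usual route to a uniform degree is to bound the Cartier index of the moduli part of the Iitaka fibration and then apply \cite{BZ}. Floris \cite{Fl} showed that this index has no polynomial bound, even for $\PP^1$-fibrations. We prove that the \emph{local} indices have one (Section \ref{sec-main}), and we prove effective ACC and birationality theorems that need only local indices (Sections \ref{sec-bir} and \ref{sec-acc}). Real boundaries are treated in Section \ref{sec-real}.

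Section \ref{sec-bir} follows the strategy of Birkar \cite{B1}, \cite{B2}, with two numerical lemmas in place of bounded families. Polynomial birationality bounds were obtained by Bie \cite{Bie} for log Calabi--Yau surfaces and by Bie--Du--Yu \cite{BDY} in the Fano setting. Section \ref{sec-acc} makes quantitative the inductions of \cite{HMX2} and \cite{BZ}. The use of Mori fibre spaces at a pseudo-effective threshold comes from \cite[Section 8]{DHP} and \cite{G}, and uniform decompositions of real boundaries come from \cite{HLSh} and \cite{CHL}. From the preprints of 2026 we use only Theorems \ref{gmm} and \ref{uniform}, and only from Section \ref{sec-main} on.

\begin{note}
The letters $C$ and $e$ denote positive constants depending only on $n$, which may change from line to line. The coefficient of a prime divisor $P$ in $D$ is $D_P$. We write $D\preceq D'$ if $D'-D$ is $\R$-linearly equivalent to an effective divisor. The log discrepancy of a divisorial valuation $v$ is $A(v;X,\Delta)$. A $\Q$-divisor $N$ is \emph{adapted} to a boundary $B$ if $B_P\ge1-1/k_P$ for every $P$, where $k_P$ is the denominator of $N_P$. In that case the fractional parts satisfy $\{jN\}\le B$ for all $j\in\Z$.
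\end{note}

\section{On good minimal models and Calabi--Yau pairs}

In this section we collect known results.

\begin{thm}[{\cite[Theorem 11.1]{O1}, \cite[Theorem 1.1]{HJL}}]\label{gmm}
Let $(X,\Delta)$ be an lc pair with $\Q$-boundary, projective over a quasi-projective variety $U$. If $K_X+\Delta$ is pseudo-effective over $U$, then $(X,\Delta)$ has a good minimal model over $U$.
\end{thm}

\begin{defi}
An \emph{$r$-form} is a non-zero rational $r$-canonical form. Let $r$ be even. Consider a projective klt pair $(V,\Delta)$ of dimension at most $n$, an $r$-form $\omega$ with $\ddiv\omega=-r\Delta$, and a birational self-map $g$ of $V$ with $g^*\omega=\zeta\omega$, where $\zeta\in\C^*$. We denote by $\rho_n(r)$ the supremum of the orders of all such $\zeta$.
\end{defi}

\begin{thm}\label{uniform}
\begin{enumerate}
\item There is a positive integer $p$, depending only on $n$, such that $pK_V\sim0$ for every projective klt variety $V$ of dimension at most $n$ with $K_V\sim_\Q0$.
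\item The number $\rho_n(r)$ is finite.
\end{enumerate}
\end{thm}

Part (1) is a case of \cite[Theorem 1.2]{O2}. Part (2) is the character bound of \cite{O4}; see Section 1.2 there. We need it for only one value of $r$ in each dimension.

\begin{rem}
Our generalized pairs $(Z,B+M)$ are projective, $B$ is an $\R$-boundary, and $M$ is a non-negative multiple of a b-nef $\Q$-b-divisor, whose traces are also written $M$. We use the words lc, klt and dlt in the generalized sense. \emph{Log smooth} means that $(Z,B)$ is log smooth and $M$ descends to $Z$. The following facts are used freely; see \cite[Section 4]{BZ} and \cite{HL}.
\begin{enumerate}
\item An lc generalized pair has a $\Q$-factorial dlt modification. On a klt one, a divisor of log discrepancy at most $1$ can be extracted.
\item For a $\Q$-factorial dlt generalized pair with $K_Z+B+M$ not pseudo-effective, an MMP with scaling ends with a Mori fibre space. If the pair is klt and $K_Z+B+M$ is big, it ends with a minimal model.
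\item If $K_Z+B+M\equiv0$, then the steps of any MMP preserve all log discrepancies of $(Z,B+M)$.
\end{enumerate}
\end{rem}

\section{Polynomial effective birationality}\label{sec-bir}

In this section we prove a polynomial form of a case of \cite[Theorem 1.1]{B2}.

\begin{thm}\label{bir}
Let $X$ be a projective $\Q$-factorial $\epsilon$-lc variety of dimension at most $n$, where $0<\epsilon\le1$. Let $N$ be a nef and big integral divisor such that $N-K_X$ and $N+K_X$ are big. Then $|K_X+mN|$ defines a birational map for every integer $m\ge C\epsilon^{-e}$.
\end{thm}

The first lemma is the place where integrality is used.

\begin{lem}\label{quasi}
Let $(F,\Omega)$ be a projective klt pair of dimension $k\ge1$ with $\Q$-boundary. Let $N$ be a nef and big $\Q$-divisor adapted to $\Omega$, and $u\ge0$ an integer such that $uN-(K_F+\Omega)$ is nef. Let $\alpha>0$ be such that $(F,\Omega+\alpha G)$ is lc for all $0\le G\sim_\Q N$. Then
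$$\alpha\le R\bigl(u+(k+1)R^2\bigr),\qquad\text{where } R=\frac{k^k}{\alpha^kN^k}.$$
\end{lem}

\begin{proof}
We first bound the index of $N$ at a closed point $x$, using an estimate of Blum--Jonsson \cite{BJ}. Let $v$ be a divisorial valuation centred at $x$. If $\sigma^k\vol(v)<N^k$, then counting sections gives $0\le G\sim_\Q N$ with $v(G)\ge\sigma$, so $A(v;F,\Omega)\ge\alpha\sigma$. Hence the normalized volume of $(F,\Omega)$ at $x$, which is the infimum of $A(v;F,\Omega)^k\vol(v)$, is at least $\alpha^kN^k$.

Let $q$ be the least positive integer such that $qN$ is Cartier near $x$. The associated cyclic cover has degree $q$ and one point over $x$. Its crepant boundary is effective because $N$ is adapted to $\Omega$. The normalized volume is multiplied by $q$ under such a cover \cite[Theorem 1.3]{XZ}, and it is at most $k^k$ for any klt pair (\cite{LX}, \cite{LLX}). Thus $q\le R$.

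Let $\mu\colon W\to F$ be a log resolution of $\Omega$ and $N$. Write $K_W+\Omega_W=\mu^*(K_F+\Omega)$ and
$$D_j=\lceil j\mu^*N-\Omega_W\rceil=j\mu^*N+\sum_Ec_E(j)E.$$
By Riemann--Roch, $\chi(D_j)$ is a polynomial of degree at most $k$ in $j$ and the $c_E(j)$. A monomial occurs only if the divisors $E$ in it have a common point $w$. The corresponding functions $c_E$ then have a common period $q\le R$, namely the index of $N$ at $\mu(w)$. So the sequence $\chi(D_j)$ is annihilated by $\prod_{q\le R}(T^q-1)^{k+1}$, where $T$ is the shift. This operator is monic of degree at most $(k+1)R^2$.

For $j>u$ we have $\chi(D_j)=h^0(D_j)$ by Kawamata--Viehweg vanishing, and this is positive for large divisible $j$. By the recurrence it is positive for some $j$ with $u<j\le u+(k+1)R^2$. Since $\{jN\}\le\Omega$ and $\lfloor\Omega\rfloor=0$, we have $\mu_*D_j=\lfloor jN\rfloor$. Thus $jN+\ddiv(\psi)\ge0$ for some rational function $\psi$. This divisor is non-zero, and its non-zero coefficients are at least $1/R$. Therefore $\alpha\le jR$.
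\end{proof}

The second lemma replaces the use of a bounded log resolution in \cite[Section 4]{B1}.

\begin{lem}\label{compare}
Let $W$ be smooth and projective of dimension $k$, where $1\le k\le n$, and let $\pi\colon W\to\PP^k$ be surjective of degree at most $d$. Let $\Sigma\subset\PP^k$ be a reduced hypersurface of degree $\sigma\ge1$ off which the finite part of the Stein factorization of $\pi$ is \'etale. Let $(W,\Lambda)$ be sub-$\epsilon$-lc, where $0<\epsilon\le1$. Assume the following.
\begin{enumerate}
\item Each $P$ with $\Lambda_P>0$ is $\pi$-exceptional or maps into $\Sigma$.
\item There are $\Q$-divisors $G\geq 0$ on $\PP^k$ and $0\le\Gamma\le\pi^*G$ such that $K_W+\Lambda+\Gamma$ is nef.
\end{enumerate}
Let $A_0$ be the log discrepancy for the crepant pull-back of $(\PP^k,0)$, and put $b=Cd\sigma^k$ with $C$ large. Then for all $v$,
$$A(v;W,\Lambda)\ge(\epsilon/b-\deg G)A_0(v).$$
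\end{lem}

\begin{proof}
Let $\overline W\to\PP^k$ be the finite part and $\overline\Sigma$ the reduced preimage of $\Sigma$. Then $K_{\overline W}+\overline\Sigma$ is the pull-back of $K_{\PP^k}+\Sigma$. By \cite{OX} there is an lc modification $(W^c,\Sigma^c)$ of $(\overline W,\overline\Sigma)$. Thus $(W^c,\Sigma^c)$ is lc, $\Sigma^c$ is the reduced preimage of $\Sigma$ under $\pi_c\colon W^c\to\PP^k$, and $K_{W^c}+\Sigma^c$ is $\pi_c$-ample. By the negativity lemma,
\begin{equation}\label{eq-neg}
K_{W^c}+\Sigma^c\le\pi_c^*(K_{\PP^k}+\Sigma).
\end{equation}

Let $A$ be the pull-back of a hyperplane. By the bound on lengths of extremal rays, $H=K_{W^c}+\Sigma^c+(2k+1)A$ is ample. By \eqref{eq-neg}, $H\preceq(\sigma+k)A$. On the normalization of a component $E$ of $\Sigma^c$, the divisor $H$ restricts to the log canonical divisor of an lc pair with standard coefficients. So $H^{k-1}\cdot E\ge1/C$ by \cite[Theorem 1.3]{HMX2}. On the other hand $H^{k-1}\cdot\pi_c^*\Sigma\le(\sigma+k)^{k-1}\sigma d$. Hence $\pi_c^*\Sigma\le b\Sigma^c$, and we may assume $b\ge1$.

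The crepant transform of $\Lambda$ on $W^c$ is at most $(1-\epsilon)\Sigma^c$ by (1). So the trace on $W^c$ of the nef divisor $K_W+\Lambda+\Gamma$ is at most
$$K_{W^c}+\Sigma^c-(\epsilon/b)\pi_c^*\Sigma+\pi_c^*G.$$
By the negativity lemma the same inequality holds between the pull-backs to a common resolution. Thus
$$A(v;W,\Lambda)\ge A(v;W^c,\Sigma^c)+(\epsilon/b)v(\Sigma)-v(G).$$
The first term on the right is non-negative, and it is at least $A_0(v)-v(\Sigma)$ by \eqref{eq-neg}. So it is at least $(\epsilon/b)(A_0(v)-v(\Sigma))$. Finally $v(G)\le\deg G\cdot A_0(v)$, since an effective divisor of degree one on $\PP^k$ is lc.
\end{proof}

\begin{rem}\label{centres}
We recall two standard results, for $X$ and $N$ as in Theorem \ref{bir}. Fix distinct smooth points $x,y$ outside the augmented base locus of $N$. Call $G\subset X$ a \emph{centre of level $u$} if there is $0\le\Delta\sim_\Q u'N$ with $u'<u$ such that, after possibly interchanging $x$ and $y$, the pair $(X,\Delta)$ is not klt at $y$, is lc at $x$, and has a unique lc place whose centre contains $x$, this centre being $G$. We also count $X$ as a centre of level $1$.

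(1) If $G$ is a centre of level $u$ and dimension $k>0$, then there is a centre of smaller dimension and of level
$$u+\lceil2n(N^k\cdot G)^{-1/k}\rceil+1.$$
This is the Angehrn--Siu procedure; see \cite[Section 6]{K1} and \cite[Section 5]{T}. If a point is a centre of level $u$, then by Nadel vanishing, for every integer $m\ge u$, some section of $K_X+mN$ vanishes at exactly one of $x$ and $y$.

(2) Suppose that $G$ is not contained in a certain countable union of proper closed subsets of $X$, so that it is a general member of a covering family. Let $F$ be its normalization. By \cite[Theorem 4.2]{HMX2} and \cite[Section 3]{B1} there are $\Q$-divisors $\Lambda\le\Theta$ and $P\ge0$ on $F$ with
$$K_F+\Lambda\sim_\Q K_X|_F,\qquad K_F+\Theta+P\sim_\Q(K_X+uN)|_F,$$
where $(F,\Lambda)$ is sub-$\epsilon$-lc and $\Theta$ is a boundary with coefficients in a DCC set depending only on $n$. Here $P$ can be taken effective because $u'<u$.

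If $G=X$, then $\Lambda=\Theta=0$. Otherwise $\Theta$ is defined as follows. There are a birational model $Y\to X$, a prime divisor $S\subset Y$ with a contraction $h\colon S\to F$, and a $\Q$-factorial dlt pair $(Y,\Sigma_Y)$, where $\Sigma_Y$ is the reduced union of $S$ and the exceptional divisors. Write $(K_Y+\Sigma_Y)|_S=K_S+\Sigma_S$. Then $1-\Theta_D$ is the lc threshold of $h^*D$ with respect to $(S,\Sigma_S)$ over the generic point of $D$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{bir}]
Let $m$ be the least positive integer such that $|K_X+m'N|$ is birational for all $m'\ge m$. We may assume $m\ge2$. Fix effective divisors $\Gamma\sim_\Q N-K_X$ and $\Gamma'\sim_\Q N+K_X$. Since $|K_X+(m-1)N|$ is not birational, it fails to separate two distinct points $x,y$, each of which is very general in $X$. In particular they avoid the supports of $N$, $\Gamma$ and $\Gamma'$, and $|K_X+mN|$ defines an embedding near them. We use these points in Remark \ref{centres}.

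\begin{cl}\label{key}
Let $G$ be a centre of integer level $u\ge1$ and dimension $k\ge1$, and put $d=(m+1)^kN^k\cdot G$. Then $m\le C(d/\epsilon)^eu$.
\end{cl}

\begin{proof}[Proof of Claim \ref{key}]
We use the notation of Remark \ref{centres} (2). We first check that $N|_F$ is adapted to $\Theta$, as in \cite[Section 3]{B2}. Let $D$ be a prime divisor with $\Theta_D<1$, and let $E$ be a component of $h^*D$ dominating $D$, of multiplicity $l$. Then $E$ lies in no component of $\Sigma_Y-S$. So the pull-back of $N$ to $Y$ is integral near the generic point of $E$. The coefficient of $E$ in $\Sigma_S$ is $1-1/i$, where $i$ times any integral divisor on $Y$ is Cartier at that point. Hence $il(N|_F)_D\in\Z$, while $1-\Theta_D\le1/(il)$.

From now on $N$, $\Gamma$ and $\Gamma'$ also denote their pull-backs. On a resolution $W\to F$, the system $|K_X+mN|$ gives a free divisor $A\preceq(m+1)N$ defining a birational morphism. Thus
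$$1\le A^k\le d,\qquad N\cdot A^{k-1}\le d/m.$$
We may assume $u\le m$. Take $\pi\colon W\to\PP^k$ given by $k+1$ general sections of $A$. Its ramification divisor is effective and linearly equivalent to $K_W+(k+1)A$. Since $K_F+\Theta\preceq(m+1)N$, it follows that $K_F$, $\Theta$ and the push-forward to $F$ of the ramification divisor are all $\preceq C(m+1)N$. So is $\lceil\Theta\rceil$, by the DCC.

Let $D$ be the reduced union of the ramification divisor, the strict transform of $\Theta$, and the divisors exceptional over $F$. By \cite[Lemma 3.2]{HMX1} and pushing forward to $F$,
$$D\cdot A^{k-1}\le2^k\vol\bigl(K_W+D+2(2k+1)A\bigr)\le Cd.$$
Let $\Sigma$ be the union of a hyperplane and the divisorial part of $\pi(D)$. It has degree at most $Cd$.

If $0\le H\sim_\Q N$ on $W$, then $H$ is nef, so $H\le\pi^*\pi_*H$ by the negativity lemma. Also $\deg\pi_*H\le d/m$. Hence $v(H)\le(d/m)A_0(v)$. We apply Lemma \ref{compare} to the crepant pull-back of $\Lambda$, to $\Gamma$, and to the divisor $\pi_*(\Gamma+\Gamma')$ of degree at most $2d/m$. With $b\le Cd^{k+1}$ we obtain
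$$A(v;F,\Lambda)\ge a\,\frac dm\,A_0(v),\qquad\text{where } a=\frac{\epsilon m}{bd}-2.$$

If $a<2(u+2)$, the claim holds. Assume otherwise. Then $A(v;F,\Lambda)\ge a\,v(H)$ for all $H$ as above. Put $\Omega=\Theta+P+\Gamma$. The divisor $\Omega-\Lambda$ is effective and $\Omega-\Lambda+\Gamma'\sim_\Q(u+2)N$. Therefore $A(v;F,\Omega)\ge\frac12A(v;F,\Lambda)$. So $(F,\Omega)$ is klt, $K_F+\Omega\sim_\Q(u+1)N$, and Lemma \ref{quasi} applies with $\alpha=\epsilon m/(4bd)\le a/2$. Since $d\ge1$, we have $R\le(8kbd/\epsilon)^k$. The inequality $\alpha\le R(u+1+(k+1)R^2)$ now gives the claim.
\end{proof}

By Remark \ref{centres} (1) there are centres $G_0=X,G_1,\dots,G_j$, with $j\le n$ and $G_j$ a point, of levels $u_0=1$ and $u_{i+1}=u_i+\lceil2nw_i\rceil+1$. Here $w_i=(N^{k_i}\cdot G_i)^{-1/k_i}$ and $k_i=\dim G_i$. By the choice of $x$ and $y$ we have $u_j\ge m$. Moreover
$$m/u_i\le C\bigl(\max\{1,m/u_{i+1}\}/\epsilon\bigr)^e.$$
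This is clear if $u_{i+1}\le6u_i$. Otherwise $w_i\ge u_{i+1}/(4n)$, and it follows from Claim \ref{key}. Descending induction on $i$ gives $m=m/u_0\le C\epsilon^{-e}$.
\end{proof}

\section{An effective form of the ACC}\label{sec-acc}

In this section we write $L=K_Z+B+M$. We treat ordinary pairs and bases of Iitaka fibrations together, by means of the following definition.

\begin{defi}\label{adm}
Let $\varphi$ be a non-decreasing function on $[2,\infty)$ with $\varphi(x)\ge x^2$. A class of generalized pairs of dimension at most $n$ is \emph{$\varphi$-admissible} if the following hold for every member $(Z,B+M)$ and every $x\ge2$.
\begin{itemize}
\item[(A1)] Let $Z'$ be $\Q$-factorial, projective and birational to $Z$. Let $B'$ be a boundary such that each prime divisor of $Z'$ either has coefficient $1$ in $B'$, or is a divisor on $Z$ with equal coefficients in $B$ and $B'$. Then $(Z',B'+M)$ is a member.
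\item[(A2)] If the member is lc, then adjunction to a general fibre of a contraction gives a member. If $Z$ is also $\Q$-factorial, so does adjunction to the normalization of a component of $\lfloor B\rfloor$.
\item[(A3)] Let $Z$ be a $\Q$-factorial klt Fano variety of Picard number one, with $L$ ample. Suppose that $K_Z+xN$ is nef for every ample integral divisor $N$, that at most $4(n+1)$ coefficients of $B$ are $\ge1/2$, and that none lies in $(1-1/x,1)$. Then $K_Z+\varphi(x)L$ is nef.
\item[(A4)] If the member is log smooth, and $L$ and $K_Z+xL$ are big, then $\vol(\varphi(x)L)\ge1$.
\end{itemize}
For $t\ge2$, the class satisfies $P_k(t)$ if $K_Z+tL$ is big and $\vol(tL)\ge1$ for every lc member with $1\le\dim Z\le k$ and $L$ big.
\end{defi}

\begin{lem}\label{gap}
Suppose that an admissible class satisfies $P_k(t)$ with $k\ge1$, and put $\delta=1/(t+1)$. Let $(Z,B+M)$ be a $\Q$-factorial member with $\dim Z\le k+1$.
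\begin{enumerate}
\item If $(Z,(1-\delta)(B+M))$ is lc, then so is $(Z,B+M)$.
\item Let $Z\to T$ be a Mori fibre space with $L$ ample over $T$. Let $(Z,\Gamma+cM)$ be lc, with $\Gamma\ge(1-\delta)B$, $c\ge1-\delta$, and $-(K_Z+\Gamma+cM)$ nef over $T$. Then $(Z,B+M)$ is lc, $T$ is a point, $\dim Z=k+1$, and $\lfloor B\rfloor$ and $\lfloor\Gamma\rfloor$ have no common component.
\item If $\dim Z\le k$, the member is klt, and $L\equiv0$, then $(Z,(1-\delta)(B+M)+\delta\Pi)$ is klt for every $0\le\Pi\equiv B+M$.
\end{enumerate}
\end{lem}

\begin{proof}
We first deduce (2) from (1) for the same member. By (1) it is lc. The divisor
$$\delta(K_Z+tL)=K_Z+(1-\delta)(B+M)$$
is anti-nef over $T$. By (A2) and $P_k(t)$, a general fibre must have dimension $k+1$. If $E$ were a common component of $\lfloor B\rfloor$ and $\lfloor\Gamma\rfloor$, then
$$\delta(K_Z+E+tL)=K_Z+E+(1-\delta)(B-E+M)$$
would be anti-nef. Its restriction to the normalization $V$ of $E$ is $\delta(K_V+\Diff_V(0)+tL|_V)$, which is big by $P_k(t)$. This is a contradiction.

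We prove (1) by induction on $\dim Z$. It is clear for curves. Consider $\Q$-factorial members with a decomposition $B=S+D$, where $S$ is reduced and $D\ge0$, such that the lc threshold $c$ of $D+M$ with respect to $(Z,S)$ lies in $[1-\delta,1)$. A counterexample to (1) gives one, with $S=0$.

Take a dlt modification $\pi\colon Z_1\to Z$ of $(Z,S+c(D+M))$. Let $D_1$ be the strict transform of $D$, and $S_1$ that of $S$ plus the reduced exceptional divisor. Then $(Z_1,S_1+D_1+M)$ is a member. Its threshold is larger than $c$, because near the generic point of each lc centre of the dlt model $D_1$ vanishes and $M$ descends. By the ACC for generalized lc thresholds \cite[Theorem 1.5]{BZ}, after repeating this step we may assume that $(Z_1,S_1+D_1+M)$ is lc.

Now $L_1=\pi^*L-G$, where $G$ is effective, exceptional and non-zero. By \cite[Lemma 3.6.2]{BCHM}, some component $E$ of $G$ is covered by $\pi$-contracted curves on which $L_1$ is positive. Let $V$ be a small $\Q$-factorialization of a general fibre of the Stein factorization of $\pi|_E$. By (A2) and (A1) it carries an lc member $(V,B_V+M_V)$, and $-L_V$ is not pseudo-effective. Adjunction from $(Z_1,S_1)$ gives a dlt pair $(V,\Gamma_V)$ with
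$$(1-c)(K_V+\Gamma_V)+cL_V\equiv0.$$
A $(K_V+\Gamma_V)$-MMP ends with a Mori fibre space on which $L_V$ is relatively ample. The generalized pair $(V,(1-c)\Gamma_V+cB_V+cM_V)$ stays lc, with numerically trivial log canonical divisor. Since $\dim V<\dim Z\le k+1$, this contradicts (2) in lower dimension.

Suppose that (3) fails. Then for some $0<\sigma<\delta$ the pair $(Z,(1-\sigma)(B+M)+\sigma\Pi)$ is klt and has a divisor $E$ of log discrepancy less than $\delta$. Extract $E$ if it is exceptional, and give it coefficient $1$ in $B$. For the resulting member, $L$ is numerically a positive multiple of $E$. Lowering the coefficient of $E$ in the klt pair, we can run a $(-E)$-MMP. It ends with a Mori fibre space that contradicts (2), because $\dim Z\le k$.
\end{proof}

\begin{thm}\label{acc}
There is an integer $s$, depending only on $n$, such that every $\varphi$-admissible class satisfies $P_n(\varphi^{\circ s}(2))$.
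\end{thm}

\begin{proof}
Call a number \emph{controlled} if it is at most $\varphi^{\circ s}(2)$ with $s$ depending only on $n$. If $x$ is controlled, so are $\varphi(x)$ and $Cx^e$. We use induction on the dimension $k$ of an lc member with $L$ big. Passing to a log resolution and adding the reduced exceptional divisor, we may assume that the member is log smooth. By (A4) it is enough to find a controlled $x$ such that $K_Z+xL$ is pseudo-effective.

\begin{case}
$k=1$.
\end{case}

We may assume that $Z=\PP^1$ and $\deg L<1/2$. Let $1-t_1\le\dots\le1-t_p$ be the coefficients of $B$ that are at least $1/2$, so that $p\le4$. Let $L_j$ be obtained from $L$ by raising the last $p-j$ of them to $1$. Put $x_0=2$ and $x_{j+1}=4\varphi(x_j)$. Let $j\in\{0,\dots,p\}$ be maximal such that $t_i\ge1/x_i$ for all $1\le i\le j$. By (A1) and (A3), $\deg L_j\ge2/\varphi(x_j)$. Hence
$$\deg L\ge\deg L_j-4/x_{j+1}\ge1/\varphi(x_j),$$
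which suffices.

\begin{case}
$k\ge2$, and $P_{k-1}(t)$ holds with $t$ controlled.
\end{case}

Put $\delta=1/(t+1)$ and $\eta_0=(\delta/2k)^k/(2t)$. We use Lemma \ref{gap} with $k-1$ in place of $k$. Call an lc member of dimension $k$ \emph{critical} if $Z$ is $\Q$-factorial and klt of Picard number one, $L$ is ample, and
$$K_Z+\tau(B+M)\equiv0\quad\text{for some }\tau\in[1-\eta_0,1).$$
Then $(Z,\tau(B+M))$ is klt. Let $H$ be the numerical class of $B+M$, so that $-K_Z\equiv\tau H$ and $L\equiv(1-\tau)H$.

\begin{cl}\label{alpha}
For a critical member, $(Z,\frac\delta2\Pi)$ is klt for all $0\le\Pi\equiv H$. In particular $H^k\le(2k/\delta)^k$.
\end{cl}

\begin{proof}[Proof of Claim \ref{alpha}]
Otherwise $(Z,c(B+M)+\sigma\Pi)$ is lc but not klt for some $\sigma\in(0,\delta/2]$, where $c=\tau-\sigma\ge1-\delta$. Let $(Z_1,\Gamma+cM)$ be a dlt modification and $S=\lfloor\Gamma\rfloor\ne0$. Form a member on $Z_1$ by giving the components of $S$ coefficient $1$. Its divisor $L_1$ is big, since the original member is lc. A $(-S)$-MMP ends with a Mori fibre space on which $S$ and $L_1$ are relatively ample. This contradicts the last assertion of Lemma \ref{gap} (2). The bound on $H^k$ follows by imposing a large multiplicity at a smooth point.
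\end{proof}

\begin{cl}\label{eps}
For a critical member, $(Z,\tau(B+M))$ is $\eta_0$-lc.
\end{cl}

\begin{proof}[Proof of Claim \ref{eps}]
First, $\lfloor B\rfloor=0$ for every critical member. Indeed, for a component $E$ of $\lfloor B\rfloor$ the class $H-E$ is nef, so $P_{k-1}(t)$ and Claim \ref{alpha} would give
$$1\le(tL)^{k-1}\cdot E\le(t\eta_0)^{k-1}H^k\le t\eta_0(2k/\delta)^k=1/2.$$

Now suppose that $E$ has log discrepancy at most $\eta_0$ for $(Z,\tau(B+M))$. Extract $E$ if necessary, let $(Z_1,\Gamma+\tau M)$ be the crepant pull-back, and form a member $(Z_1,B_1+M)$ by giving $E$ coefficient $1$. Then $L_1$ is big and $\Gamma\ge(1-\eta_0)B_1$. A $(-E)$-MMP does not contract $E$ and ends with a Mori fibre space. By Lemma \ref{gap} (2), the resulting member is critical. It has $E$ with coefficient $1$, a contradiction.
\end{proof}

Fix a critical member. By Claim \ref{eps} and Theorem \ref{bir} applied to $-2K_Z$, we have $H^k\ge1/(Ct^e)$. Let $N\equiv\theta H$ be an ample integral divisor. By Claim \ref{alpha}, Lemma \ref{quasi} applies to $(Z,0)$ and $N$ with $u=0$ and $\alpha=\delta/(2\theta)$. Here $R=(2k/\delta)^k/H^k\le Ct^e$. Thus $1/\theta\le Ct^e$, so $K_Z+Ct^eN$ is nef.

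Suppose in addition that $1-\tau\le\eta_0/2$. By Claim \ref{eps} the coefficients of $B$ are at most $1-\eta_0/2$. The coefficients of $\tau B$ have sum at most $k+1$, by the non-negativity of the complexity \cite[Corollary 1.3]{BMSZ}. So (A3) applies with some $x=Ct^e$. It gives $\tau\le\varphi(x)(1-\tau)$. We conclude that every critical member satisfies
$$1-\tau\ge\eta:=\min\{\eta_0/2,\ 1/(2\varphi(x))\}.$$

We return to the log smooth member. If $K_Z+(1-\eta)(B+M)$ were not pseudo-effective, its MMP would end, by Lemma \ref{gap} (2), with a critical member having $1-\tau<\eta$. Hence $K_Z+(1/\eta-1)L$ is pseudo-effective, and $1/\eta$ is controlled.
\end{proof}

We now introduce the two classes. For a DCC set $I$, let $\mathcal P(I)$ consist of the pairs of dimension at most $n$, with $M=0$, whose coefficients have the form $(k-1+w)/k$ with $k\in\Z_{>0}$ and $w\in I_+\cap[0,1]$.

\begin{prop}\label{classP}
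The class $\mathcal P(I)$ satisfies $P_n(\varphi_I^{\circ s}(2))$, with $s$ depending only on $n$. If $I\subset\frac1\lambda\Z$, it satisfies $P_n(C\lambda^e)$.
\end{prop}

\begin{proof}
We show that the class is admissible for an iterate of $\varphi_I$ of order depending only on $n$. Condition (A1) is clear, and (A2) follows from Shokurov's formula for the different; see \cite[Section 3.4]{HMX2}.

In (A3), let $N$ be the ample generator of the Weil divisors modulo numerical equivalence. Then $-K_Z\equiv qN$ with an integer $q\le x$. For a coefficient that is less than $1/2$ or equal to $1$ we can take $k=1$, and for the others $k\le x$. So there is an integer $\kappa\le x^{4n+4}$ such that $\kappa B$ has coefficients in $I_+$. Thus $\kappa L\equiv(w-\kappa q)N$ with $w\in I_+$, and $w-\kappa q\ge\gamma_I(x^{4n+5})$. This gives (A3).

In (A4) we have $B\preceq(x+1)L$, and the non-zero coefficients of $B$ are at least $\gamma_I(2)/2$. Also $\vol(K_Z+\lceil B\rceil)\ge1/C$ by \cite[Theorem 1.3]{HMX2}. Since $K_Z+\lceil B\rceil\preceq(1+2(x+1)/\gamma_I(2))L$, this gives (A4).

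Now apply Theorem \ref{acc}. For the last assertion, note that $\varphi_I(x)\le\lambda x^2$.
\end{proof}

\begin{defi}
Let $R\ge2$. The class $\mathcal Q(R)$ consists of the generalized pairs of dimension at most $n$, with $B$ and $M$ rational, that satisfy the following.
\begin{itemize}
\item[(Q1)] $M$ descends to a smooth model on which every point has a neighbourhood where $jM$ is Cartier for some integer $1\le j\le R$.
\item[(Q2)] $rL$ is adapted to $B$ for some integer $1\le r\le R$.
\end{itemize}
Here $M$ is an actual b-divisor, not a $\Q$-linear equivalence class.
\end{defi}

\begin{prop}\label{classQ}
Let $(Z,B+M)\in\mathcal Q(R)$ be lc with $L$ big, and let $r$ be as in (Q2). Then $|\lfloor jL\rfloor|$ defines a birational map for every multiple $j\ge CR^e$ of $r$.
\end{prop}

\begin{proof}
Consider the class whose members of dimension $d$ are those of $\mathcal Q(R^{2^{n-d}})$. We show that it is admissible for $\varphi(x)=C(Rx)^e$. In checking the conditions we write $R$ for the parameter of the member at hand, and $k_P$ for the denominator of $rL_P$. Note that $k_P=1$ if $B_P<1/2$. Condition (A1) is clear, and so is (A2) for general fibres.

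For the rest of (A2), let $V$ be the normalization of a component $E$ of $\lfloor B\rfloor$. The coefficient $M_E$ has denominator $a\le R$. Subtract from $M$ the principal $\Q$-b-divisor $M_E\cdot\ddiv(\psi)$, where $\psi$ has order one along $E$, and replace $r$ by $ar$. The pair now lies in $\mathcal Q(R^2)$, and $M$ can be restricted to a b-divisor $M^V$ on $V$ satisfying (Q1). Generalized adjunction gives an lc pair $(V,B^V+M^V)$ with
$$B^V+M^V=\Diff_V(0)+(B-E+M)|_V,\qquad B^V\ge\Diff_V(B-E).$$

Let $Q$ be a prime divisor with $B^V_Q<1$. Its coefficient in $\Diff_V(0)$ is $1-1/i$, where $i$ times any integral divisor on $Z$ is Cartier at the generic point of the image of $Q$. Thus
$$0<1-B^V_Q\le\frac1i\Bigl(1-\sum B_P\Bigr),$$
with the sum over the $P\ne E$ through that point. So at most one of these $P$ has $k_P>1$. Let $k$ be this $k_P$, or $1$ if there is none. Then $ikr(B^V+M^V)_Q\in\Z$ and $1-B^V_Q\le1/(ik)$. This is (Q2) on $V$.

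In (A3) we have $k_P\le x$ if $B_P<1$, and $k_P\le R$ if $B_P=1$. So $\kappa L$ is integral for some integer $\kappa\le R(Rx)^{4n+4}$. Then $K_Z+x\kappa L$ is nef.

For (A4) we prove more: under its hypotheses there is a divisor $A$ on $Z$ such that
\begin{equation}\label{eq-A}
|A|\text{ is birational and }A\preceq C(Rx)^eL.
\end{equation}
Put $\sigma=1/(4x+4)$ and $r'=r\lceil2/\sigma\rceil$. If $B_P<1/2$, put $B'_P=B_P$. Otherwise choose $B'_P\in[(1-2\sigma)B_P,(1-\sigma)B_P]$ with $r'(B'_P+M_P)\in\Z$. Then $(Z,B'+M)$ is $\sigma$-lc, and $r'L'$ is integral, where $L'=K_Z+B'+M$. Moreover
$$L'-\tfrac12L=2\sigma(K_Z+xL+M)+\bigl(B'-(1-2\sigma)B\bigr)$$
is big. Hence $L'$ and $r'L'\pm K_Z$ are big. On a minimal model of $(Z,B'+M)$, Theorem \ref{bir} applies to $N=r'L'$ with $\epsilon=\sigma$. The strict transform on $Z$ of the resulting system gives $A\preceq(m+1)r'L'\preceq(m+1)r'L$ with $m\le Cx^e$. This proves \eqref{eq-A}.

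To finish, we may assume by (A1) that the given pair is log smooth, with the same $r$. By Theorem \ref{acc}, $K_Z+CR^eL$ is big. By \eqref{eq-A}, the divisor $(j-1)L+M-(2n+1)A$ is big for $j\ge CR^e$. By \cite[Lemma 2.3.4]{HMX1}, the divisor
$$K_Z+\lceil(j-1)L+M\rceil=\lceil jL-B\rceil$$
defines a birational map. If $r$ divides $j$, it is at most $\lfloor jL\rfloor$ by (Q2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

We first show that $\rho_n$ controls the index of an lc Calabi--Yau pair and the local indices of a moduli part. The following argument is due to Fujino and Koll\'ar; compare \cite[Section 2]{FG1}, \cite[Chapter 4]{K2} and \cite{O4}.

\begin{lem}\label{source}
Let $f\colon X\to U$ be a contraction of relative dimension at most $n$ onto a point or a smooth curve, and let $0\in U$. Let $(X,\Delta)$ be lc, with $\ddiv\omega=-r\Delta$ for an $r$-form $\omega$, where $r$ is even. If $U$ is a curve, assume that $f^{-1}(0)$ contains an lc centre. Let $g$ be a birational self-map of $X$ over an automorphism of $U$ fixing $0$, with $g^*\omega=\zeta\omega$ and $\zeta\in\C^*$. Then $\zeta$ has order at most $\rho_n(r)$.
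\end{lem}

\begin{proof}
We may assume that $(X,\Delta)$ is dlt and not klt. Let $W\subset f^{-1}(0)$ be an lc centre of least dimension. Adjunction gives a klt pair $(W,\Delta_W)$ and a residue $\omega_W$ with divisor $-r\Delta_W$.

Take a monomial valuation along $W$ with $\Q$-linearly independent weights. It has log discrepancy zero and residue field $\C(W)$. Its image under $g$ also has log discrepancy zero, so it is monomial along an lc centre $W'\subset f^{-1}(0)$. Comparing rational ranks gives $\dim W'\le\dim W$, hence equality. So $g$ induces a birational map $W\dashrightarrow W'$. The two systems of monomial coordinates differ by units and a unimodular matrix. As $r$ is even, this map pulls $\omega_{W'}$ back to $\zeta\omega_W$.

On the other hand, $W$ and $W'$ are $\PP^1$-linked by \cite[Theorem 4.40]{K2}. The links give a birational map $W'\dashrightarrow W$ that identifies the residues of even degree \cite[Proposition 4.69]{K2}. The composite multiplies $\omega_W$ by $\zeta$.
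\end{proof}

\begin{lem}\label{cbf}
Let $(X,\Delta)$ be a projective lc pair of dimension at most $n$, with $r\Delta$ integral and $r$ even. Let $f\colon X\to Y$ be a contraction with $\dim Y>0$ and $K_X+\Delta\sim_{\Q,f}0$. Let $g$ be a crepant birational self-map of $(X,\Delta)$ over an automorphism $\bar g$ of $Y$ of finite order. Let $\omega$ be a $g$-invariant $r$-form such that $\ddiv\omega+r\Delta$ is vertical. Denote by $q\colon X\to Z=Y/\langle\bar g\rangle$ the induced map.

Then there is an lc member $(Z,B+M)$ of $\mathcal Q\bigl((r\rho_n(r))^n\bigr)$ such that $\ddiv\omega+r\Delta=rq^*L$ and $rL$ is adapted to $B$. The log discrepancy of a prime divisor $P$ over $Z$ is the lc threshold $t_P$ of $q^*P$ with respect to $(X,\Delta)$ over the generic point of $P$.
\end{lem}

\begin{proof}
The divisor $\ddiv\omega+r\Delta$ is the pull-back of a $\bar g$-invariant $\Q$-Cartier divisor on $Y$, which defines $L$. The canonical bundle formula (see \cite[Theorem 3.6]{FG2}) writes the pull-back of $L$ to $Y$ as $K_Y+B_Y+M_Y$, where $B_Y$ is the discriminant and $M_Y$ is b-nef. Define $K_Y$ by a form pulled back from $Z$. Then all these b-divisors are $\bar g$-invariant. By the Hurwitz formula they descend to an lc generalized pair on $Z$ with log discrepancies $t_P$.

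Let $P$ be a prime divisor on $Z$, and let $l$ be the multiplicity in $q^*P$ of a divisor on $X$ dominating $P$. Then $lrL_P\in\Z$ and $t_P\le1/l$. So $B\ge0$ and $rL$ is adapted to $B$.

Let $Z'$ be a resolution to which $M$ descends with simple normal crossing support. For (Q1) it is enough to show that $rM_P$ has denominator at most $\rho_n(r)$ for each $P\subset Z'$. Replace $Y$ by the normalization of $Z'$ in $\C(Y)$, and $(X,\Delta)$ by a crepant sub-pair mapping to it. Let $z$ be a local equation of $P$ and put
$$\nu=r\bigl((K_{Z'})_P+1+M_P\bigr).$$
Over the generic point of $P$, the multivalued form $z^{-\nu}\omega$ has divisor $-r(\Delta+t_Pq^*P)$. It thus defines a sub-lc pair with an lc place over $P$. Cutting $Z'$ by general hyperplanes and taking residues, we may assume that $Z'$ is a curve.

Take a Galois cover $U\to Z'$ that factors through $Y$ and on which $z^\nu$ is a rational function. Let $\sigma$ generate the inertia group at a point $0$ over $P$. It acts on $Y$ as some power $\bar g^j$. So $(g^j,\sigma)$ acts birationally on the main component of $X\times_YU$. It multiplies $\omega'=z^{-\nu}\omega$ by a root of unity whose order is the denominator of $\nu$.

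On a log resolution $W$ of this component write $\ddiv\omega'=-r(\Delta^+-\Delta^-)$, where $\Delta^\pm\ge0$ have no common component. After shrinking $U$ invariantly around $0$, the pair $(W,\Delta^+)$ is lc, and some component $E$ of the fibre over $0$ has coefficient $1$. We have $K_W+\Delta^+\sim_\Q\Delta^-$, and on the generic fibre $\Delta^-$ is exceptional over the original generic fibre of $f$. Hence on a good minimal model of $(W,\Delta^+)$ over $U$, the divisor $\Delta^-$ is a combination of whole fibres. Only components of $\Delta^-$ are contracted, so $E$ survives, and $\Delta^-$ vanishes near the fibre over $0$. After shrinking $U$ again, Lemma \ref{source} applies.
\end{proof}

\begin{thm}\label{rho}
For every even $\lambda$ we have $\rho_n(\lambda)\le C\lambda^e$.
\end{thm}

\begin{proof}
Let $(X,\Delta)$ be klt, with $\ddiv\omega=-\lambda\Delta$ and $g^*\omega=\zeta\omega$. Pass to a $\Q$-factorial terminalization. Its prime divisors are exactly those of log discrepancy at most $1$. So $g$ is an isomorphism in codimension one that preserves $\Delta$.

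Fix a small rational $\eta>0$ and replace $X$ by a $\Q$-factorial good minimal model of the klt pair $(X,(1+\eta)\Delta)$. We still have $\ddiv\omega=-\lambda\Delta$. The map $g$ is crepant for $(X,\Delta)$ and for $(X,(1+\eta)\Delta)$, hence for $(X,0)$. Let $f\colon X\to Y$ be the contraction defined by $K_X+(1+\eta)\Delta\sim_\Q\eta\Delta$. Log pluricanonical representations of lc pairs with semi-ample log canonical divisor are finite \cite[Theorem 1.1]{FG1}. So $g$ induces an automorphism $\bar g$ of $Y$ of finite order $h$. The divisor $\Delta$ is vertical, and a general fibre $F$ is klt with $K_F\sim_\Q0$.

By Theorem \ref{uniform} there is an even $p$, depending only on $n$, such that $pK_F\sim0$ and crepant birational self-maps of $F$ act trivially on $H^0(pK_F)$. The $p$-forms on $X$ with vertical divisor span a one-dimensional $\C(Y)$-vector space. On it $g$ acts semilinearly and $g^h$ acts trivially. By Hilbert's Theorem 90 it contains a $g$-invariant $p$-form $\xi$. Since $\omega^p/\xi^\lambda\in\C(Y)$, we get $\zeta^{ph}=1$. It remains to bound $h$, and we may assume $k=\dim Y>0$.

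Apply Lemma \ref{cbf} to $(X,0)$, $g$ and $\xi$. We obtain $q\colon X\to Z$ and $(Z,B+M)\in\mathcal Q(R_0)$, where $R_0$ depends only on $n$. We have $\Delta=q^*H$ for an effective ample $\Q$-divisor $H\sim_\Q-L$. Let $P$ be a component of $H$, and let $l$ be the multiplicity in $q^*P$ of a divisor dominating $P$. Then $lH_P\ge1/\lambda$, so
$$1-B_P\le1/l\le\lambda H_P.$$

On a log resolution $Z'\to Z$, form a member of $\mathcal Q(R_0)$ by giving coefficient $1$ to the exceptional divisors and to the components of $H$. Since $(X,(1+\eta)\Delta)$ is klt, $(Z,B+(1+\eta)H+M)$ is lc. So the divisor $L'$ of this member is at least the pull-back of $L+(1+\eta)H\sim_\Q\eta H$, and is big. Its push-forward is at most $L+\lambda H$. By Proposition \ref{classQ},
$$\lambda^kH^k\ge\vol(L')\ge1/C.$$

The pull-back $H_Y$ of $H$ to $Y$ has volume $hH^k$. By Proposition \ref{classP} and Lemma \ref{gap} (3), there is $\delta\ge1/(C\lambda^e)$ such that $(X,\delta f^*\Pi)$ is klt for all $0\le\Pi\sim_\Q H_Y$. So such a $\Pi$ has multiplicity less than $k/\delta$ at a fixed general point of $Y$. Therefore $hH^k\le(k/\delta)^k$, and $h\le C\lambda^e$.
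\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\lambda$ is even. By Theorem \ref{gmm} we may replace $(X,\Delta)$ by a good minimal model, since this preserves $H^0(m(K_X+\Delta))$ for all multiples $m$ of $\lambda$. Let $f\colon X\to Z$ be the contraction defined by $K_X+\Delta$, and let $(F,\Delta_F)$ be a general fibre.

The Weil divisor $\lambda(K_F+\Delta_F)$ is torsion, of some order $h$. On the associated cyclic cover $(F',\Delta_{F'})$, which is lc, there is a $\lambda$-form with divisor $-\lambda\Delta_{F'}$. A generator of the Galois group multiplies it by a primitive $h$-th root of unity. By Lemma \ref{source} and Theorem \ref{rho},
$$r:=\lambda h\le C\lambda^e.$$
If $Z$ is a point, take $m=r$.

Otherwise there is an $r$-form $\omega$ on $X$ such that $\ddiv\omega+r\Delta$ is vertical. Apply Lemma \ref{cbf} with $g$ the identity. By Theorem \ref{rho} we get an lc member $(Z,B+M)$ of $\mathcal Q(C\lambda^e)$ such that $L$ is ample, $rL$ is adapted to $B$, and $r(K_X+\Delta)\sim rf^*L$. By Proposition \ref{classQ}, $|\lfloor mL\rfloor|$ defines a birational map for some multiple $m\le C\lambda^e$ of $r$. Its sections pull back to sections of $m(K_X+\Delta)$. Hence $|m(K_X+\Delta)|$ is non-empty and defines a map birational to $f$.
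\end{proof}

\begin{ex}\label{example}
We show that $e\ge2^{n-1}$ for $n\ge2$, by a familiar construction with Sylvester sequences (compare \cite{ETW}). Let $\lambda\ge2$. Put $h_i=\lambda h_1\cdots h_{i-1}+1$ for $1\le i<n$, and $h_n=\lambda h_1\cdots h_{n-1}$. Then $\sum_{i=1}^n1/h_i=1/\lambda$ and $h_n>\lambda^{2^{n-1}}$. For general hyperplanes $H_0,\dots,H_n$ in $\PP^{n-1}$, the boundary
$$B=\frac1\lambda H_0+\sum_{i=1}^n\Bigl(1-\frac1{h_i}\Bigr)H_i$$
is klt and $K_{\PP^{n-1}}+B\sim_\Q0$.

The $\Q$-divisor $\lambda(K_{\PP^{n-1}}+B)$ defines a cyclic cover $Y$ with group $G$ of order $h_n/\lambda$. The crepant boundary $B_Y$ has coefficients $1/\lambda$ and $1-1/\lambda$. We have $\lambda(K_Y+B_Y)\sim0$, and $G$ acts faithfully on the generating section. Let $G$ act on an elliptic curve $E$ by translations, freely, and let $(X,\Delta)$ be the quotient of $(Y,B_Y)\times E$. This is a klt pair of dimension $n$ with $\lambda\Delta$ integral and $K_X+\Delta\equiv0$. For $m>0$, the divisor $\lfloor m(K_X+\Delta)\rfloor$ has a non-zero section only if $h_n$ divides $m$.
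\end{ex}

\section{Effective non-vanishing theorem for real boundaries}\label{sec-real}

\begin{proof}[Proof of Theorem \ref{real}]
By Proposition \ref{classP} we can choose $s$ so that $\mathcal P(I)$ satisfies $P_n(1/\delta-1)$. Pass to a log resolution and add the reduced exceptional divisor to the strict transforms of $\Delta$ and $\Delta'$. Since sections push forward, we may assume that $(X,\Delta)$ and $(X,\Delta')$ are log smooth. By Theorem \ref{main} it is enough to show that $K_X+\Delta'$ is pseudo-effective.

If it is not, run its MMP to a Mori fibre space $X'\to T$. There $K_{X'}+\Delta$ is pseudo-effective, hence nef over $T$. Numerical triviality over $T$ is a rational affine condition on the boundary. It fails for $\Delta'$, so it fails for $\Delta$. Thus $K_{X'}+\Delta$ is ample over $T$. This contradicts Lemma \ref{gap} (2) with $k=n$ and $\Gamma=\Delta'$.
\end{proof}

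\begin{proof}[Proof of Corollary \ref{cor}]
(1) We may assume that $1\in I$ and that $(X,\Delta)$ is log smooth. Take $\delta$ as above. Partition $I\setminus\{0\}$ into finitely many sets $J$ with $(1-\delta)\sup J\le\min J$. Let $I_0$ consist of their minima and, where they exist, their maxima. Define $\Delta_0\le\Delta$ by lowering each coefficient in $J\setminus I_0$ to $\min J$.

Suppose that $K_X+\Delta_0$ is not pseudo-effective, and run its MMP to a Mori fibre space $X'\to T$. Since $K_{X'}+\Delta$ is nef over $T$, some component of $\Delta-\Delta_0$ is ample over $T$. Its coefficient in $\Delta$ is not maximal in its set $J$, so we may raise it within $J$. This gives a boundary $\Delta^+$ with coefficients in $I$ such that $K_{X'}+\Delta^+$ is ample over $T$ and $\Delta_0\ge(1-\delta)\Delta^+$. This contradicts Lemma \ref{gap} (2).

Now write the vector of elements of $I_0$ as a convex combination of sufficiently close rational vectors in its rational envelope. This choice depends only on $n$ and $I$. It gives $\Delta_0=\sum a_j\Delta_j$, and Theorem \ref{real} applies to $\Delta_0$ and each $\Delta_j$. Take for $m_j$ the factorial of the resulting bound.

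(2) Let $I=\{v_1,\dots,v_l\}$ be the set of coefficients. Below, $c$ denotes constants depending only on $n$, $d$ and $l$. By Liouville's inequality, a non-zero combination of $1,v_1,\dots,v_l$ with integer coefficients of size at most $y$, where $y\ge2$, has absolute value at least $(y\lambda)^{-c}$. So the non-zero numbers among the $v_i$ and $1-v_i$ are at least $\lambda^{-c}$. The minimum defining $\gamma_I(x)$ is attained with $w\le x+1$, so $\varphi_I(x)\le(x\lambda)^c$. Hence $\delta\ge\lambda^{-c}$.

Renumber so that $1,v_1,\dots,v_k$ is a basis of the $\Q$-span of $I\cup\{1\}$, and write $v_i=\ell_i(v_1,\dots,v_k)$ with rational affine forms $\ell_i$. Apply Cramer's rule to the conjugates of these equations under $k+1$ embeddings for which the matrix of the basis is invertible. It shows that the coefficients of the $\ell_i$ have height at most $\lambda^c$. The rational envelope of $(v_1,\dots,v_l)$ is the image of $\ell=(\ell_1,\dots,\ell_l)$.

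Enclose $(v_1,\dots,v_k)$ in a cube of side $1/Q$ with vertices in $\frac1Q\Z^k$. For a suitable integer $Q\le\lambda^c$, the images of the vertices under $\ell$ define boundaries $\Delta_j\ge(1-\delta)\Delta$, each with a common denominator at most $\lambda^c$. They lie in the rational envelope of $\Delta$, and their convex hull contains $\Delta$. Theorem \ref{real} gives $m_j\le\lambda^c$.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Bie]{Bie} P. Bie, Sharp volume bounds in Picard rank one and polynomial bounds for log Calabi--Yau surfaces, arXiv:2609.23763.

\bibitem[BDY]{BDY} P. Bie, P. Du and Z. Yu, Sharp polynomial upper bounds for anticanonical volumes, arXiv:2610.10537.

\bibitem[B1]{B1} C. Birkar, Anti-pluricanonical systems on Fano varieties, Ann. of Math. \textbf{190} (2019).

\bibitem[B2]{B2} C. Birkar, Geometry of polarised varieties, Publ. Math. IH\'ES \textbf{137} (2023).

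\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BZ]{BZ} C. Birkar and D.-Q. Zhang, Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[BJ]{BJ} H. Blum and M. Jonsson, Thresholds, valuations, and K-stability, Adv. Math. \textbf{365} (2020).

\bibitem[BMSZ]{BMSZ} M. Brown, J. McKernan, R. Svaldi and H. Zong, A geometric characterization of toric varieties, Duke Math. J. \textbf{167} (2018).

\bibitem[CHL]{CHL} G. Chen, J. Han and J. Liu, On effective log Iitaka fibrations and existence of complements, Int. Math. Res. Not. (2024).

\bibitem[DHP]{DHP} J.-P. Demailly, C. D. Hacon and M. P\u{a}un, Extension theorems, non-vanishing and the existence of good minimal models, Acta Math. \textbf{210} (2013).

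\bibitem[ETW]{ETW} L. Esser, B. Totaro and C. Wang, Calabi--Yau varieties of large index, preprint (2022).

\bibitem[Fl]{Fl} E. Floris, Bounds on the denominators in the canonical bundle formula, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[FG1]{FG1} O. Fujino and Y. Gongyo, Log pluricanonical representations and the abundance conjecture, Compos. Math. \textbf{150} (2014).

\bibitem[FG2]{FG2} O. Fujino and Y. Gongyo, On the moduli b-divisors of lc-trivial fibrations, Ann. Inst. Fourier \textbf{64} (2014).

\bibitem[G]{G} Y. Gongyo, Remarks on the non-vanishing conjecture, arXiv:1201.1128.

\bibitem[HMX1]{HMX1} C. D. Hacon, J. McKernan and C. Xu, On the birational automorphisms of varieties of general type, Ann. of Math. \textbf{177} (2013).

\bibitem[HMX2]{HMX2} C. D. Hacon, J. McKernan and C. Xu, ACC for log canonical thresholds, Ann. of Math. \textbf{180} (2014).

\bibitem[HL]{HL} J. Han and Z. Li, Weak Zariski decompositions and log terminal models for generalized pairs, Math. Z. \textbf{302} (2022).

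\bibitem[HaLS]{HLSh} J. Han, J. Liu and V. V. Shokurov, ACC for minimal log discrepancies of exceptional singularities, arXiv:1903.04338.

\bibitem[Ha]{Ha} K. Hashizume, On the non-vanishing conjecture and existence of log minimal models, Publ. Res. Inst. Math. Sci. \textbf{54} (2018).

\bibitem[HJL]{HJL} Z. Hu, Y. Ji and K. Liu, Log abundance via pluricanonical nonvanishing, arXiv:2612.25116.

\bibitem[HuLS]{HLS} Z. Hu, K. Liu and Y. Shen, Uniform indices and effective Iitaka fibrations, arXiv:2612.25064.

\bibitem[K1]{K1} J. Koll\'ar, Singularities of pairs, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997).

\bibitem[K2]{K2} J. Koll\'ar, \textit{Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200} (2013).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \textit{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134} (1998).

\bibitem[LLX]{LLX} C. Li, Y. Liu and C. Xu, A guided tour to normalized volume, in \textit{Geometric analysis}, Progr. Math. \textbf{333} (2020).

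\bibitem[LX]{LX} Y. Liu and C. Xu, K-stability of cubic threefolds, Duke Math. J. \textbf{168} (2019).

\bibitem[OX]{OX} Y. Odaka and C. Xu, Log-canonical models of singular pairs and its applications, Math. Res. Lett. \textbf{19} (2012).

\bibitem[O1]{O1} OpenAI, Log abundance in characteristic zero, preprint, 24 September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, Uniform pluricanonical Iitaka fibrations, preprint, 3 October 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, Uniform log Iitaka fibrations and bounded moduli denominators, preprint, 4 October 2026; and Uniform effective log Iitaka fibrations for fourfolds, preprint, 26 September 2026, github.com/openai/math.

\bibitem[O4]{O4} OpenAI, Uniform indices for semi-log-canonical log Calabi--Yau pairs, preprint, 5 October 2026, github.com/openai/math.

\bibitem[T]{T} S. Takayama, Pluricanonical systems on algebraic varieties of general type, Invent. Math. \textbf{165} (2006).

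\bibitem[XZ]{XZ} C. Xu and Z. Zhuang, Uniqueness of the minimizer of the normalized volume function, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}
\end{document}
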